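\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ind}{\operatorname{Ind}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Non-unitarity along a fundamental weight, and poles of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The automorphic $L$-functions in the constant terms of Eisenstein series are expected to have no poles to the right of $\Re s=1$. For generic cusp forms, Shahidi proved absolute convergence to the right of $\Re s=2$. We show that every partial Langlands--Shahidi $L$-function is holomorphic for $\Re s>1$, with no assumption towards the Ramanujan conjecture.

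The proof is a non-unitarity theorem at a single finite place. Like Miller, we consider the limits of intertwining operators as the parameter goes to $\infty$ along fundamental weights. A Bernstein element of the Iwahori--Hecke algebra is a product of such limits, and its norm on vectors of Steinberg type is controlled by a Richardson orbit in the dual group.
\end{abstract}

\section{Introduction}\label{sec:intro}

Locating the poles of automorphic $L$-functions is one of the basic problems of the Langlands program. The Ramanujan conjecture would make the Euler products of generic cusp forms converge absolutely for $\Re s>1$. Without it, even holomorphy in that half-plane is difficult. This paper proves holomorphy there for all the $L$-functions of the Langlands--Shahidi method.

We first recall the setting. Let $G$ be a connected quasi-split reductive group over a number field $k$, let $P=MN$ be a maximal parabolic subgroup, and let $\pi$ be a unitary, globally generic, cuspidal automorphic representation of $M(\A)$. Let $\varpi_P$ be the sum of the absolute fundamental weights attached to the simple roots outside $M$. It grades the nilradical of the dual parabolic subalgebra,
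\begin{equation}\label{grading}
 \mathfrak n^\vee \ = \ r_1\oplus\cdots\oplus r_m,
\end{equation}
and acts by $j$ on the representation $r_j$ of ${}^LM$. Fix a finite set $S$ of places, containing the archimedean ones, outside which $G$ and $\pi$ are unramified. Langlands \cite{Lan} found the partial $L$-functions $L^S(s,\pi,r_j)$ in the constant term of the Eisenstein series induced from $\pi\otimes|\cdot|^{s\varpi_P}$, and deduced their meromorphic continuation.

Shahidi \cite[Theorem 5.1]{Sh88} proved that these Euler products converge absolutely for $\Re s>2$. Much more is known when the $L$-function can be moved to a general linear group by functoriality, or has a suitable integral representation. Kim \cite{Kim1,Kim2} and Kim--Shahidi \cite{KS} excluded poles in further cases by observing that a residue of an Eisenstein series is unitary at every place. Their arguments use a place at which $\pi$ is tempered or nearly so, or a classification of the relevant unitary representations. To our knowledge, the strip $1<\Re s\le 2$ has remained open in general.

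\begin{thm}[Holomorphy Theorem]\label{thm:L}
For all $G$, $P$ and $\pi$ as above and every $j$, the function $L^S(s,\pi,r_j)$ is holomorphic for $\Re s>1$.
\end{thm}

The theorem covers, for example, the exterior cube for $GL_7$ and $GL_8$, the representation $\Lambda^2\otimes\mathrm{std}$ for $GL_5\times GL_4$ and $GL_7\times GL_2$, and the $L$-functions of degree $64$ for type $D_7$ and degree $56$ for type $E_7$. The half-plane cannot be enlarged, as the Riemann zeta function shows. We make no claim about zeros, absolute convergence, or the local factors at $S$.

A related non-unitarity result appears in Miller's paper \cite{Mil}. He shows that, as the parameter of a real principal series goes to $\infty$ along a fundamental weight $\varpi_\beta$, the long intertwining operator tends to that of the Levi subgroup, followed by the Weyl element $w_{\mathrm{long}}w_{\mathrm{long},\beta}^{-1}$. He examines this limit on a few $K$-types, and concludes that a dominant parameter with $\varpi_\beta$-coefficient greater than $1$ is not unitary. This inequality has been proved for all real groups by Davis and Mason-Brown \cite{DM}, and a $p$-adic analogue is treated in \cite{JLLM}.

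We need a conclusion of the same shape for parameters $\nu_M+s\varpi_P$, where $\nu_M$ comes from $\pi$. These need not be dominant, so the results just quoted do not bound $s$ by $1$. Nor can one deform $s$ back from $\infty$ as in \cite{Mil}: if $\nu_M\neq0$, the ray $s>1$ may cross walls. We use a factorization, whose factors are analogues of Miller's limiting operators. Over $\R$ the limiting Weyl element is a unitary operator. Over a $p$-adic field it is a Hecke operator, whose size can be computed on each type. It is this size that bounds $s$.

Let $h_P$ be the dominant neutral element of an $\mathfrak{sl}_2$-triple for the Richardson orbit, the nilpotent orbit of the dual Lie algebra that meets $\mathfrak n^\vee$ densely. With the notation of Section~\ref{sec:background}, the main local result is as follows.

\begin{thm}[Limiting Theorem]\label{thm:limit}
Let $G$ be split over a nonarchimedean local field with residue field of order $q$, and let $P=MN$ be any standard parabolic subgroup. Let $x$ be a dominant cocharacter whose centralizer is $M$. Then the Bernstein element $\theta_x$ is a product of limits of parahoric intertwining operators and a unitary element.

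Suppose that $V$ is a finite-dimensional module for the Iwahori--Hecke algebra, with an invariant Hermitian form that is positive definite on the space $V[M]$ of sign vectors for $M$. Then
\begin{equation}\label{normbound}
 \pair{\theta_xv}{\theta_xv} \ \le \ q^{\pair{h_P}{x}}\,\pair vv \qquad (v\in V[M]).
\end{equation}
\end{thm}

This gives a bound for the poles of the Eisenstein series themselves. Using the Killing form $(\,,\,)$, put
\begin{equation}\label{sP}
 s_P \ = \ \frac{(h_P,\varpi_P)}{2\,(\varpi_P,\varpi_P)}.
\end{equation}

\begin{thm}\label{thm:E}
Let $P$ be maximal, and let $\pi$ be a unitary cuspidal automorphic representation of $M(\A)$. Suppose that $\pi_v$ is unramified and generic at one finite place $v$ where $G$ splits. Then the Eisenstein series induced from $\pi\otimes|\cdot|^{s\varpi_P}$ are holomorphic for $\Re s>s_P$. Moreover $s_P\le1$, with equality if and only if $h_P=2\varpi_P$.
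\end{thm}

No step of the proof is case by case. Besides Kim's observation, it rests on Springer's formula for the square of the longest element of a Hecke algebra, on Lusztig's $a$-function, and on the unitary structure of graded Hecke algebra modules due to Barbasch and Moy.

Section~\ref{sec:background} fixes notation and states the local results that we quote. Section~\ref{sec:limits} computes the limiting operators and their sizes, and factors $\theta_x$. Theorem~\ref{thm:limit} is proved in Section~\ref{sec:prooflimit}. Theorems~\ref{thm:E} and~\ref{thm:L} are proved in Section~\ref{sec:global}, which ends with the example of $E_8$.

\section{Hecke-algebraic background and notation}\label{sec:background}

Until Section~\ref{sec:eis}, $G$ is a split connected reductive group over a nonarchimedean local field $F$, with uniformizer $p$ and residue field of order $q$. We do not distinguish groups from their $F$-points. Fix a split maximal torus $T$ and a Borel subgroup containing it. Write $\Phi$, $\Phi^+$, $W$ and $X_*$ for the roots, positive roots, Weyl group and cocharacter lattice. A standard parabolic subgroup $P=MN$ has corresponding data $\Phi_M$, $\Phi_M^+$ and $W_M$. The elements $\varpi_P$ and $h_P$ are defined as in the introduction. They lie in $\Q\Phi$, inside a Cartan subalgebra of the dual Lie algebra $\mathfrak g^\vee$.

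Induction and Jacquet modules are normalized, and the character $|\cdot|^\nu$ takes the value $q^{-\pair\nu x}$ at $x(p)$.

The extended affine Weyl group $X_*\rtimes W$ acts on $X_*\otimes\R$. Let $t_x$ denote translation by $x$, and let $C$ be the base alcove, which belongs to the standard Iwahori subgroup $I$. Give $I$ volume $1$. The Iwahori--Hecke algebra $\mathcal H$ has the basis
\[
 T_w \ = \ q^{-\ell(w)/2}\,\mathbf 1_{IwI}.
\]
We have $T_wT_{w'}=T_{ww'}$ when lengths add, and $(T_s-q^{1/2})(T_s+q^{-1/2})=0$ for a simple affine reflection $s$. A Hermitian form on an $\mathcal H$-module is \emph{invariant} if $T_w^*=T_{w^{-1}}$. The form on the $I$-fixed vectors of a unitary representation is invariant. For dominant $x$, the Bernstein element is $\theta_x=T_{t_x}$.

Let $J$ be a set of simple affine reflections generating a finite group $W_J$. Write $w_J$ for its longest element, $n_J$ for its number of reflections, and $\mathcal H_J$ for its Hecke algebra. We label the simple $\mathcal H_J$-modules by representations of $W_J$ as usual, so that $\sgn$ corresponds to $T_s\mapsto-q^{-1/2}$. The space of \emph{sign vectors} in a module $V$ is
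\[
 V[J] \ = \ \{v\in V : T_sv=-q^{-1/2}v \text{ for all } s\in J\}.
\]
When $J$ is the set of simple reflections of $W_M$, we write $V[M]$.

We quote the following five results.

\medskip\noindent
{\bf (A) Jacquet modules} \cite{Cas,BK}. For an admissible representation $X$, the projection from $X^I$ to the $(I\cap M)$-fixed vectors of the Jacquet module along $P$ is bijective. It commutes with $T_w$ for $w\in W_M$. If $x$ is dominant and central in $M$, it carries $\theta_x$ to the action of $x(p)$.

\medskip\noindent
{\bf (B) Generic representations} \cite{BM94,CS}. There is a generic character $\psi_0$ such that every irreducible $\psi_0$-generic representation of $M$ with Iwahori-fixed vectors contains a nonzero sign vector for $W_M$.

\medskip\noindent
{\bf (C) Springer's formula} \cite[Theorem 9.2.2]{GP}. For an irreducible representation $\sigma$ of $W_J$, let $z(\sigma)$ be the scalar by which the sum of all reflections acts. The element $T_{w_J}^2$ is central in $\mathcal H_J$, and acts on the corresponding module by $q^{z(\sigma)}$.

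\medskip\noindent
{\bf (D) Cells} \cite[Chapters 4--5]{Lu84}, \cite{Lu03}. Let $\le_{LR}$ be the Kazhdan--Lusztig preorder on the irreducible representations of $W_J$, normalized so that $\sgn$ is smallest. Tensoring with $\sgn$ reverses it. If $\sigma\le_{LR}\sigma'$ then $a(\sigma)\ge a(\sigma')$, and
\begin{equation}\label{za}
 z(\sigma) \ = \ a(\sigma\otimes\sgn)-a(\sigma).
\end{equation}
For $A\subset J$, let $\Delta_A$ be the product of the positive roots of $W_A$. This polynomial generates an irreducible representation $\sigma_A$ of $W_J$, the Macdonald representation. It belongs to the two-sided cell of $w_A$, and every constituent $\sigma$ of $\Ind_{W_A}^{W_J}\sgn$ satisfies $\sigma\le_{LR}\sigma_A$.

\medskip\noindent
{\bf (E) Tempered modules} \cite{KL,Lu02,BM89,BM93}; see also \cite[\S5]{BCT}. The graded Hecke algebra is generated by $\C[W]$ and $S(X_*\otimes\C)$, with $x\,s_\alpha-s_\alpha\,s_\alpha(x)=\pair\alpha x$ for simple $\alpha$. Let $e\in\mathfrak g^\vee$ be nilpotent, with neutral element $h$, Springer fiber $\mathcal B_e$ and component group $A(e)$. There is a tempered module $Y_e$ whose weights lie in $W\cdot(h/2)$, and whose restriction to $W$ is $H^*(\mathcal B_e)^{A(e)}\otimes\sgn$. Here $H^0(\mathcal B_e)$ is the trivial representation. The module $Y_e$ has a positive definite Hermitian form for which $W$ is unitary and
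\begin{equation}\label{star}
 x+x^* \ = \ \sum_{\alpha\in\Phi^+}\pair\alpha x\,s_\alpha \qquad (x\in X_*).
\end{equation}

\section{Limits of parahoric intertwining operators}\label{sec:limits}

We study three things here: the $p$-adic form of Miller's limit, its effect on Hermitian forms, and the factorization of $\theta_x$ into such limits. Throughout, $A\subset J$ are sets of simple affine reflections with $W_J$ finite.

\subsection{The limit at infinity}

Consider the unramified principal series, with parameter $\nu$, of a split group with Weyl group $W_J$. Its Iwahori-fixed vectors can be identified with $\mathcal H_J$. By Casselman's formula \cite{Cas}, the intertwining operator of a simple reflection $s_\alpha$ is, up to the constant $q^{1/2}$, multiplication by
\[
 R_{s_\alpha}(\zeta) \ = \ T_{s_\alpha}+(q^{1/2}-q^{-1/2})\frac{\zeta}{1-\zeta},
 \qquad \zeta=q^{-\pair\nu{\alpha^\vee}}.
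\]
For a reduced word $w=s_{\alpha_1}\cdots s_{\alpha_\ell}$ one therefore has
\begin{equation}\label{product}
 R(w,\nu) \ = \ R_{s_{\alpha_1}}\big(q^{-\pair\nu{\gamma_1^\vee}}\big)\cdots R_{s_{\alpha_\ell}}\big(q^{-\pair\nu{\gamma_\ell^\vee}}\big),
 \qquad \gamma_i=s_{\alpha_\ell}\cdots s_{\alpha_{i+1}}\alpha_i.
\end{equation}

\begin{lem}\label{lem:limit}
Let $\xi$ be the sum of the fundamental weights of $W_J$ attached to $J\setminus A$. For generic $\nu$,
\[
 \lim_{s\to\infty}R(w_J,\nu+s\xi) \ = \ \Lambda(J,A)\,R(w_A,\nu),
 \qquad\text{where}\quad \Lambda(J,A)=T_{w_Jw_A}.
\]
\end{lem}

\begin{proof}
Concatenate reduced words for $w_Jw_A$ and $w_A$. The roots $\gamma_i$ for the second word are the positive roots of $W_A$, and these factors of (\ref{product}) do not depend on $s$. For the first word $\pair\xi{\gamma_i^\vee}>0$, so each factor tends to $R_{s_{\alpha_i}}(0)=T_{s_{\alpha_i}}$.
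\end{proof}

This is the argument of \cite[\S4]{Mil}, with Hecke operators in place of translations. We call $\Lambda(J,A)$ a \emph{limiting operator}.

\subsection{The size of a limiting operator}

Let $A'=w_JAw_J$, and put
\begin{equation}\label{bdef}
 b(J,A) \ = \ z(\sigma_A)+n_A.
\end{equation}
Every reflection in $W_A$ sends $\Delta_A$ to $-\Delta_A$. Hence
\begin{equation}\label{beigen}
 \sum_{t}t\,\Delta_A \ = \ b(J,A)\,\Delta_A,
\end{equation}
where $t$ runs over the reflections of $W_J$ that are not in $W_A$.

\begin{lem}\label{lem:size}
Let $V$ be a finite-dimensional $\mathcal H$-module with an invariant Hermitian form, and let $\Lambda=\Lambda(J,A)$. Then $\Lambda$ maps $V[A]$ bijectively onto $V[A']$. If the form is positive definite on $V[A]$, then it is positive definite on $V[A']$, and
\[
 \pair{\Lambda v}{\Lambda v} \ \le \ q^{b(J,A)}\pair vv \qquad (v\in V[A]).
\]
\end{lem}

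\begin{proof}
Put $u=w_Jw_A$. For $s\in A$ the reflection $s'=usu^{-1}$ lies in $A'$, and $\ell(us)=\ell(u)+1$. So $T_uT_s=T_{s'}T_u$. Since $T_u$ is invertible, this proves the first claim.

We have $T_{w_J}=T_uT_{w_A}=T_{w_A}T_{u^{-1}}$. As $T_{w_J}^2$ is central in $\mathcal H_J$, it follows that
\[
 \Lambda^*\Lambda \ = \ T_{u^{-1}}T_u \ = \ T_{w_J}^2\,T_{w_A}^{-2}.
\]
The $\mathcal H_J$-isotypic components of $V$ are mutually orthogonal. Write $v\in V[A]$ as the sum of its components $v_\sigma$. These lie in $V[A]$, where $T_{w_A}^{-2}$ acts by $q^{n_A}$. By (C),
\begin{equation}\label{diagonal}
 \pair{\Lambda v}{\Lambda v} \ = \ \sum_\sigma q^{z(\sigma)+n_A}\pair{v_\sigma}{v_\sigma}.
\end{equation}
Thus positivity passes from $V[A]$ to $V[A']$.

Only constituents $\sigma$ of $\Ind_{W_A}^{W_J}\sgn$ contribute to (\ref{diagonal}). For these, (D) gives $\sigma\le_{LR}\sigma_A$ and $\sigma_A\otimes\sgn\le_{LR}\sigma\otimes\sgn$. So $a(\sigma)\ge a(\sigma_A)$ and $a(\sigma\otimes\sgn)\le a(\sigma_A\otimes\sgn)$. Now (\ref{za}) gives $z(\sigma)\le z(\sigma_A)$.
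\end{proof}

\subsection{Factoring a Bernstein element}

Let $x$ be as in Theorem~\ref{thm:limit}, so that $\pair\alpha x=0$ for $\alpha\in\Phi_M$ and $\pair\alpha x>0$ for $\alpha\in\Phi^+\setminus\Phi_M$. Put $\Delta_M=\prod_{\alpha\in\Phi_M^+}\alpha$. Factoring Weyl group elements into terms $w_Jw_A$ is a familiar device; see \cite{How,Lu95}. The factorization we need is read off from the line $\R x$.

\begin{lem}\label{lem:factor}
There are pairs $A_i\subset J_i$ $(1\le i\le n)$, with $W_{J_i}$ finite, and an element $\omega$ of length zero, such that
\begin{equation}\label{factor}
 \theta_x \ = \ \Lambda(J_1,A_1)\cdots\Lambda(J_n,A_n)\,T_\omega.
\end{equation}
If $A_0$ denotes the set of simple reflections of $W_M$, then $A_{i-1}=w_{J_i}A_iw_{J_i}$ and $A_n=\omega A_0\omega^{-1}$. The number $B(x)=\sum_i b(J_i,A_i)$ satisfies
\begin{equation}\label{Beigen}
 \sum_{\alpha\in\Phi^+}\pair\alpha x\,s_\alpha\Delta_M \ = \ B(x)\,\Delta_M.
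\end{equation}
\end{lem}

\begin{proof}
The affine root hyperplanes containing $\R x$ are the hyperplanes $\alpha=0$ with $\alpha\in\Phi_M$. Call the other hyperplanes that meet this line \emph{transversal}. Choose a point $y_0\in\R x\cap\overline C$ on no transversal hyperplane. Going from $y_0$ to $y_0+x$, let $y_1,\dots,y_n$ be the successive points that lie on transversal hyperplanes. They cut the segment into $n+1$ pieces.

For $0\le i\le n$, let $C_i$ be the alcove whose closure contains the $i$th piece, and which lies on the same side as $C$ of every hyperplane containing $\R x$. Then $C_0=C$ and $C_n=C+x$. The hyperplanes separating $C_{i-1}$ from $C_i$ are exactly the transversal ones through $y_i$.

Let $W_i\supset W_M$ be the finite group generated by the reflections fixing $y_i$. Let $w_i$ be its longest element relative to $C_{i-1}$, and let $w_M$ be the longest element of $W_M$. Every hyperplane through $y_i$ separates $C_{i-1}$ from $w_iC_{i-1}$, and applying $w_M$ undoes this for precisely the hyperplanes containing $\R x$. Hence $C_i=w_Mw_iC_{i-1}$.

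Put $g_0=1$ and $g_i=w_Mw_ig_{i-1}$, so that $g_iC=C_i$. Define $J_i$ and $A_i$ by
\[
 W_{J_i}=g_i^{-1}W_ig_i=g_{i-1}^{-1}W_ig_{i-1},\qquad W_{A_i}=g_i^{-1}W_Mg_i.
\]
These are standard parabolic subgroups, since they are the stabilizers of points of $\overline C$ in the affine Weyl group. We obtain
\[
 u_i \ := \ g_{i-1}^{-1}g_i \ = \ w_{A_{i-1}}w_{J_i},\qquad W_{A_i}=u_i^{-1}W_{A_{i-1}}u_i.
\]
So $A_i=w_{J_i}A_{i-1}w_{J_i}$ and $u_i=w_{J_i}w_{A_i}$, which means that $T_{u_i}=\Lambda(J_i,A_i)$.

Since $g_nC=t_xC$, we have $t_x=u_1\cdots u_n\omega$ with $\omega$ of length zero. Lengths add in this product, because the segment crosses each hyperplane at most once. This proves (\ref{factor}). As $t_x$ commutes with $W_M$, we also have $A_n=\omega A_0\omega^{-1}$.

Finally, conjugate by $g_i$ and take linear parts. This identifies $W_{A_i}\subset W_{J_i}$ with the inclusion of $W_M$ in the Weyl group of $\{\alpha:\pair\alpha{y_i}\in\Z\}$. So (\ref{beigen}) reads
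\[
 \sum_{\substack{\alpha\in\Phi^+\setminus\Phi_M\\ \pair\alpha{y_i}\in\Z}} s_\alpha\Delta_M \ = \ b(J_i,A_i)\,\Delta_M.
\]
A root $\alpha\in\Phi^+\setminus\Phi_M$ takes integer values at exactly $\pair\alpha x$ points of the segment. Summing over $i$ gives (\ref{Beigen}).
\end{proof}

\section{Proof of the Limiting Theorem~\ref{thm:limit}}\label{sec:prooflimit}

The factorization is (\ref{factor}). Let $V$ be as in the theorem. The element $T_\omega$ preserves the form and maps $V[M]=V[A_0]$ onto $V[A_n]$. Apply Lemma~\ref{lem:size} to the pairs $(J_n,A_n),\dots,(J_1,A_1)$ in turn. The form remains positive definite on each $V[A_i]$, and we obtain
\begin{equation}\label{firstbound}
 \pair{\theta_xv}{\theta_xv} \ \le \ q^{B(x)}\pair vv\qquad (v\in V[M]).
\end{equation}
It remains to prove that $B(x)\le\pair{h_P}x$.

Let $e\in\mathfrak n^\vee$ be a Richardson element, and let $\mathcal P_e$ be the variety of conjugates of the dual parabolic subalgebra whose nilradical contains $e$. It is finite, and $A(e)$ permutes it transitively. By Borho--MacPherson \cite{BoM}, compatibly with $A(e)$,
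\[
 \operatorname{Hom}_{W_M}\big(\sgn,H^i(\mathcal B_e)\big) \ \cong \ H^{i-2|\Phi_M^+|}(\mathcal P_e).
\]
So $H^*(\mathcal B_e)^{A(e)}$ contains the sign character of $W_M$ exactly once. It occurs in degree $2|\Phi_M^+|=2\dim\mathcal B_e$, that is, in the Springer representation of $e$. For a Richardson element, the Springer representation is the Macdonald representation generated by $\Delta_M$ \cite{HS,BoM}.

It follows that the $W_M$-fixed vectors in the module $Y_e$ of (E) form a line. This line is spanned by a vector $\eta$ that corresponds to $\Delta_M\otimes\sgn$. By (\ref{Beigen}),
\[
 \sum_{\alpha\in\Phi^+}\pair\alpha x\,s_\alpha\,\eta \ = \ -B(x)\,\eta.
\]
In the graded Hecke algebra, $x$ commutes with $W_M$. So $\eta$ is an eigenvector of $x$, and its eigenvalue is the real number $\frac12\pair{wh_P}x$ for some $w\in W$. Apply (\ref{star}) to $\eta$ and pair with $\eta$. Since $\eta$ has positive norm,
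\[
 B(x) \ = \ -\pair{wh_P}x.
\]
The element $-h_P$ is $W$-conjugate to $h_P$, and both $h_P$ and $x$ are dominant. Therefore $B(x)\le\pair{h_P}x$, and (\ref{firstbound}) gives (\ref{normbound}). \hfill$\square$

\section{Proving the Holomorphy Theorem}\label{sec:global}

Kim's observation turns a pole of an Eisenstein series into a unitary representation at each place. We first show that this representation cannot exist when $\Re s>s_P$. We then pass from Eisenstein series to $L$-functions by Shahidi's induction.

\subsection{Non-unitarity along the ray}

The parabolic subgroup in this subsection is proper but need not be maximal. This matters because a maximal $k$-parabolic need not remain maximal at a split place.

\begin{lem}\label{lem:local}
Let $\tau$ be an irreducible generic representation of $M$ with Iwahori-fixed vectors and unitary central character. Suppose that an admissible unitary representation $X$ of $G$ has a nonzero map to $\Ind_P^G(\tau\otimes|\cdot|^{-s\varpi_P})$. Then $\Re s\le s_P$.
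\end{lem}

\begin{proof}
The $F$-points of the adjoint torus of $G$ act on $G$ by automorphisms. These preserve $P$ and $M$, fix $T$ pointwise, and permute the generic characters for $M$ transitively. They also carry Iwahori subgroups of $M$ to Iwahori subgroups. After twisting everything by one of them, we may assume that $\tau$ is $\psi_0$-generic. By (B), $\tau$ then has a nonzero sign vector, and so does any unramified twist of $\tau$.

Use the Killing form to choose a cocharacter $x$ that is a positive multiple of $\varpi_P$. It is dominant, and its centralizer is $M$. By Frobenius reciprocity, the Jacquet module of $X$ maps onto $\tau\otimes|\cdot|^{-s\varpi_P}$. On this representation the central element $x(p)$ acts by a scalar $\lambda$ with
\[
 |\lambda| \ = \ q^{\pair{\varpi_P}x\Re s}.
\]

Put $V=X^I$. Taking Iwahori-fixed vectors and taking sign vectors are both exact. So by (A), the finite-dimensional space $V[M]$ is stable under $\theta_x$, and has a nonzero quotient on which $\theta_x$ acts by $\lambda$. It therefore contains an eigenvector with eigenvalue $\lambda$. For this vector, (\ref{normbound}) says that $|\lambda|^2\le q^{\pair{h_P}x}$. Thus
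\[
 \Re s \ \le \ \frac{\pair{h_P}x}{2\pair{\varpi_P}x} \ = \ s_P. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:sP}
We have $s_P\le1$, with equality if and only if $h_P=2\varpi_P$.
\end{lem}

\begin{proof}
This time choose a cocharacter $x$ that is a positive multiple of $h_P$. Let $U$ be the irreducible representation of the dual group with highest weight $x$. Since $-h_P$ is conjugate to $h_P$, the lowest weight of $U$ is $-x$.

The largest eigenvalue of $h_P$ on $U$ is $d=\pair{h_P}x$. So a Richardson element $e\in\mathfrak n^\vee$ satisfies $e^d\ne0$ on $U$. On the other hand, $e$ raises the grading of $U$ by $\varpi_P$ by at least $1$, and this grading runs from $-\pair{\varpi_P}x$ to $\pair{\varpi_P}x$. Hence $d\le2\pair{\varpi_P}x$, that is,
\[
 (h_P,h_P) \ \le \ 2\,(h_P,\varpi_P).
\]
By the Cauchy--Schwarz inequality, $\|h_P\|\le2\|\varpi_P\|$. Applying it once more gives $(h_P,\varpi_P)\le2\|\varpi_P\|^2$, with equality only for $h_P=2\varpi_P$.
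\end{proof}

\subsection{Eisenstein series}\label{sec:eis}

We return to the global setting. Let $P'=M'N'$ be the standard parabolic subgroup conjugate to the opposite of $P$. Let $w$ be the shortest Weyl element carrying $M$ to $M'$ and the roots of $N$ to negative roots, and let $M(s)$ be its global intertwining operator. Then $w\varpi_P=-\varpi_{P'}$. The negative of the long Weyl element is an isometry that sends $\varpi_P$ to $\varpi_{P'}$ and $h_P$ to $h_{P'}$, so $s_{P'}=s_P$.

We use the following facts from Langlands' theory \cite[\S IV.1, \S IV.3]{MW}. In $\Re s>0$, the Eisenstein series and $M(s)$ have the same poles, and these are simple. The residues of the Eisenstein series at such a pole $s_0$ form a space of automorphic forms that are square-integrable modulo the center. The constant term along $P'$ embeds this space in the representation induced from the cusp forms of type $w\pi\otimes|\cdot|^{-s_0\varpi_{P'}}$.

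\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $s_0$ be a pole with $\Re s_0>0$, and let $v$ be the given place. A nonzero residue generates a unitary representation $X$ of $G(k_v)$. It embeds in a finite direct sum of copies of
\[
 \Ind_{P'(k_v)}^{G(k_v)}\big(w\pi_v\otimes|\cdot|^{-s_0\varpi_{P'}}\big).
\]
So $X$ is admissible and has a nonzero map to one copy. The representation $w\pi_v$ is unramified, generic and unitary. Lemma~\ref{lem:local} gives $\Re s_0\le s_{P'}=s_P$. The last assertion of the theorem is Lemma~\ref{lem:sP}.
\end{proof}

\subsection{$L$-functions}

We need two results of Shahidi for globally generic $\pi$.
\begin{enumerate}
\item Every $L^S(s,\pi,r_j)$ converges absolutely for $\Re s>2$, and so is holomorphic and nonzero there \cite[Theorem 5.1]{Sh88}.
\item For $j\ge2$, the function $L^S(s,\pi,r_j)$ is the function $L^S(s,\pi',r_1')$ attached to a maximal parabolic subgroup of another quasi-split group and a unitary, globally generic, cuspidal representation $\pi'$ of its Levi factor; see \cite[\S4]{Sh88} and \cite[Proposition 4.1]{Sh90}.
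\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
By the second result, it suffices to treat $j=1$. There are infinitely many finite places at which $G$ splits and $\pi$ is unramified, and $\pi$ is generic at all of them. By Theorem~\ref{thm:E}, $M(s)$ is holomorphic for $\Re s>1$.

Take a factorizable section that is spherical outside $S$. Langlands' formula \cite{Lan,Sh88} expresses the action of $M(s)$ on it as the product of the local operators $M_v(s)$, $v\in S$, with the scalar
\begin{equation}\label{ratio}
 c(s) \ = \ \prod_{j=1}^m\frac{L^S(js,\pi,r_j)}{L^S(1+js,\pi,r_j)}.
\end{equation}
(In one common convention the contragredient of $\pi$ appears here. This is harmless, as it satisfies the same hypotheses.) The local operators have no zeros: at any given point $s_0$, there is a flat section on which $M_v(s)$ has either a pole or a nonzero value \cite[\S5]{Sh88}. Choosing such a section at each $v\in S$, we see that a pole of $c(s)$ would be a pole of $M(s)$. So $c(s)$ is holomorphic for $\Re s>1$.

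Now rewrite (\ref{ratio}) as
\[
 L^S(s,\pi,r_1) \ = \ c(s)\,\prod_{j=1}^mL^S(1+js,\pi,r_j)\,\prod_{j=2}^mL^S(js,\pi,r_j)^{-1}.
\]
When $\Re s>1$, every $L$-function in the two products is evaluated at a point with real part greater than $2$. It is holomorphic and nonzero there by the first result. Hence $L^S(s,\pi,r_1)$ is holomorphic for $\Re s>1$.
\end{proof}

\subsection{Particular details for $E_8$}

The proofs do not depend on this subsection, which illustrates the constant $s_P$. Table~\ref{E8table} is computed from the weighted Dynkin diagrams in \cite{CM}. For two of the maximal parabolic subgroups, Theorem~\ref{thm:E} also excludes a pole of the Eisenstein series at $s=1$.

\begin{table}[ht]
\begin{center}
\begin{tabular}{c|c|c|c|c}
$\varpi_P$ & type of $M$ & Richardson orbit & $h_P$ & $s_P$\\
\hline
$\varpi_1$ & $D_7$ & $2A_2$ & $2\varpi_1$ & $1$\\
$\varpi_2$ & $A_7$ & $D_4(a_1)+A_2$ & $2\varpi_2$ & $1$\\
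$\varpi_3$ & $A_6+A_1$ & $A_4+A_2+A_1$ & $\varpi_3+\varpi_6$ & $13/14$\\
$\varpi_4$ & $A_4+A_2+A_1$ & $A_6+A_1$ & $\varpi_1+\varpi_4+\varpi_6$ & $29/30$\\
$\varpi_5$ & $A_4+A_3$ & $E_8(a_7)$ & $2\varpi_5$ & $1$\\
$\varpi_6$ & $D_5+A_2$ & $A_4+A_2$ & $2\varpi_6$ & $1$\\
$\varpi_7$ & $E_6+A_1$ & $D_4(a_1)$ & $2\varpi_7$ & $1$\\
$\varpi_8$ & $E_7$ & $A_2$ & $2\varpi_8$ & $1$
\end{tabular}
\end{center}
\caption{The bound $s_P$ for the maximal parabolic subgroups of $E_8$, in Bourbaki's numbering.\label{E8table}}
\end{table}

The fourth row gives a check on Section~\ref{sec:prooflimit}. Take $x=\varpi_4$, identifying weights with coweights. The points $y_i$ of Lemma~\ref{lem:factor} are the multiples of $x$ by fractions with denominator at most $6$. In one period there are $1,1,2,2,4,2$ such fractions with denominators $1,\dots,6$. The corresponding groups $W_{J_i}$ have types
\[
 E_8,\quad E_7+A_1,\quad E_6+A_2,\quad A_7+A_1,\quad A_4+A_4,\quad A_5+A_2+A_1.
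\]
By (\ref{za}) and (\ref{bdef}), $b(J,A)=a(\sigma_A\otimes\sgn)$, and these numbers are $22,10,5,3,2,1$. So
\[
 B(x) \ = \ 22+10+2\cdot5+2\cdot3+4\cdot2+2\cdot1 \ = \ 58.
\]
On the other side, $\pair{h_P}x=(\varpi_1+\varpi_4+\varpi_6,\varpi_4)=10+30+18=58$, while $2\pair{\varpi_P}x=60$.

\begin{thebibliography}{99}

\bibitem{BCT} D.~Barbasch, D.~Ciubotaru and P.~Trapa, \emph{Dirac cohomology for graded affine Hecke algebras}, Acta Math. 209 (2012), 197--227.

\bibitem{BM89} D.~Barbasch and A.~Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989), 19--37.

\bibitem{BM93} D.~Barbasch and A.~Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993), 611--635.

\bibitem{BM94} D.~Barbasch and A.~Moy, \emph{Whittaker models with an Iwahori fixed vector}, Contemp. Math. 177 (1994), 101--105.

\bibitem{BoM} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque 101--102 (1983), 23--74.

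\bibitem{BK} C.~Bushnell and P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. 77 (1998), 582--634.

\bibitem{Cas} W.~Casselman, \emph{The unramified principal series of $p$-adic groups I}, Compositio Math. 40 (1980), 387--406.

\bibitem{CS} K.~Y.~Chan and G.~Savin, \emph{Iwahori component of the Gelfand--Graev representation}, Math. Z. 288 (2018), 125--133.

\bibitem{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem{DM} D.~Davis and L.~Mason-Brown, \emph{The FPP conjecture for real reductive groups}, arXiv:2411.01372.

\bibitem{GP} M.~Geck and G.~Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem{HS} R.~Hotta and T.~A.~Springer, \emph{A specialization theorem for certain Weyl group representations and an application to the Green polynomials of unitary groups}, Invent. Math. 41 (1977), 113--127.

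\bibitem{How} R.~Howlett, \emph{Normalizers of parabolic subgroups of reflection groups}, J. London Math. Soc. 21 (1980), 62--80.

\bibitem{JLLM} D.~Jiang, B.~Liu, C.-H.~Lo and L.~Mason-Brown, \emph{The FPP conjecture for $p$-adic groups}, arXiv:2509.18320.

\bibitem{KL} D.~Kazhdan and G.~Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987), 153--215.

\bibitem{Kim1} H.~Kim, \emph{Langlands--Shahidi method and poles of automorphic $L$-functions: application to exterior square $L$-functions}, Canad. J. Math. 51 (1999), 835--849.

\bibitem{Kim2} H.~Kim, \emph{Langlands--Shahidi method and poles of automorphic $L$-functions II}, Israel J. Math. 117 (2000), 261--284.

\bibitem{KS} H.~Kim and F.~Shahidi, \emph{Symmetric cube $L$-functions for $GL_2$ are entire}, Ann. of Math. 150 (1999), 645--662.

\bibitem{Lan} R.~P.~Langlands, \emph{Euler products}, Yale University Press, 1971.

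\bibitem{Lu84} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, Princeton University Press, 1984.

\bibitem{Lu95} G.~Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Internat. Math. Res. Notices (1995), 517--589.

\bibitem{Lu02} G.~Lusztig, \emph{Cuspidal local systems and graded Hecke algebras III}, Represent. Theory 6 (2002), 202--242.

\bibitem{Lu03} G.~Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

\bibitem{Mil} S.~D.~Miller, \emph{Non-unitarity outside the fundamental parallelepiped}, arXiv:2608.11355.

\bibitem{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem{Sh88} F.~Shahidi, \emph{On the Ramanujan conjecture and finiteness of poles for certain $L$-functions}, Ann. of Math. 127 (1988), 547--584.

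\bibitem{Sh90} F.~Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990), 273--330.

\end{thebibliography}

\end{document}
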